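\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Question}{Question}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\e}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\tends}{\rightsquigarrow}

\title{On the indices of periodic orbits in non-hyperbolic\\
C$^1$-generic homoclinic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of X.~Wang, a non-hyperbolic homoclinic class of a C$^1$-generic
diffeomorphism contains periodic orbits along which one Lyapunov exponent tends to $0$.
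We prove that, when the class is partially hyperbolic with one-dimensional center, this
exponent changes sign inside the class: the class contains periodic orbits of two different
indices. This was known for quasi-attractors. As a consequence, in dimension three all
homoclinic classes of a C$^1$-generic diffeomorphism far from homoclinic tangencies and
heterodimensional cycles are hyperbolic.
\end{abstract}

\section{Introduction}

The work of Liao, Ma\~n\'e, Aoki and Hayashi around the stability
conjecture~\cite{l,m,ao,h1} shows that a C$^1$-generic diffeomorphism which is not hyperbolic
has weak periodic orbits, that is, periodic orbits with a Lyapunov exponent as small as one
wishes. Wang~\cite{w1,w2} localized this result: the weak orbits can be found inside any
non-hyperbolic homoclinic class. Cheng, Crovisier, Gan, Wang and Yang~\cite{ccgwy} then showed
that such a class carries an ergodic measure with a zero exponent. These results bring an
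exponent up to $0$, but not past $0$. The following question is the version for homoclinic
classes of the conjectures of Palis and Bonatti--D\'iaz on heterodimensional cycles.

\begin{Question}[\cite{b,bcdg}; Conjecture 1 in~\cite{w2}]\label{q}
For C$^1$-generic $f\in\diff^1(M)$, must a non-hyperbolic homoclinic class contain periodic
orbits of different indices?
\end{Question}

The answer is known to be positive when the weak exponent is not separated by domination from
the neighboring exponent of the same sign~\cite{bcdg,ccgwy}, and for bi-Lyapunov stable
classes~\cite{w2}. The basic remaining case is that of a partially hyperbolic class with
one-dimensional center. There Bonatti and Crovisier~\cite[Section 1.2]{bc2} isolated the missing
step, which is also asked for in~\cite[Section 5]{c2}: if two points of the class lie on the same
strong stable leaf, can one perturb so that this happens at a \emph{periodic} point? Crovisier and
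Pujals~\cite{cp} did this for quasi-attractors, which are saturated by unstable leaves.

For a class of saddle type, the difficulty is that both points may be recurrent, so that a
perturbation meant to move one of them also moves the other by an uncontrolled amount. In this
paper we overcome this by selecting another pair of points, at a small scale, such that the past of
one of them avoids the region where the other has to be pushed. This answers Question~\ref{q} for
all classes with one-dimensional center.

\section{Precise statements}

Let $M$ be a compact Riemannian manifold without boundary and $f\in\diff^1(M)$. A point $y$ is
\emph{chain attainable} from $x$ if for every $\e>0$ some $\e$-pseudo orbit goes from $x$ to $y$.
Mutual chain attainability defines the \emph{chain recurrence classes}. The Lyapunov exponents of
a periodic orbit $Q$ are written $\chi_1(Q)\le\chi_2(Q)\le\cdots$. If $p$ is a hyperbolic
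periodic point, its \emph{index} $\ind(p)$ is its stable dimension, and $p_g$ is its continuation for
$g$ near $f$. Its \emph{homoclinic class} $H(p)$ is the closure of the transverse intersections
of $W^s(\orb(p))$ and $W^u(\orb(p))$, and is also the closure of the periodic orbits homoclinically
related to $p$. Two hyperbolic periodic orbits of different indices form a \emph{heterodimensional
cycle} if the unstable manifold of each meets the stable manifold of the other.

An invariant splitting $E\oplus F$ over an invariant compact set is \emph{dominated}, of index
$\dim E$, if $\|Df^m|_{E(x)}\|\,\|Df^{-m}|_{F(f^mx)}\|<\frac12$ for some $m\ge1$ and all $x$. We say that
a class \emph{has one-dimensional center} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$
with $E^s$ uniformly contracted, $E^u$ uniformly expanded and $\dim E^c=1$. Its points then have
strong stable and strong unstable manifolds $W^{ss}(x)$, $W^{uu}(x)$, tangent to $E^s$, $E^u$. The
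same is true for the invariant sets of nearby diffeomorphisms that lie near the class. A property is
\emph{generic} if it holds on a dense $G_\delta$ subset of $\diff^1(M)$.

\begin{maintheorem}
For C$^1$-generic $f\in\diff^1(M)$, let $H(p)$ be a non-hyperbolic homoclinic class and
$i=\ind(p)$. Then at least one of the following holds:
\begin{enumerate}
\item $H(p)$ contains a periodic orbit of index $i-1$ or $i+1$;
\item $H(p)$ has no dominated splitting of index $i$;
\item for every $\e>0$ there are periodic orbits $Q,Q'$ homoclinically related to $p$ such that
$-\e<\chi_i(Q)<0<\chi_{i+1}(Q')<\e$.
\end{enumerate}
If $H(p)$ has one-dimensional center, then item 1 holds.
\end{maintheorem}

Wang's theorem says that at least one of $\chi_i,\chi_{i+1}$ accumulates on $0$. The Main Theorem
says that, under domination, either both do or one of them crosses $0$. We do not settle
Question~\ref{q} in the remaining cases 2 and 3.

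\begin{corollary}
For C$^1$-generic $f\in\diff^1(M)$:
\begin{enumerate}
\item every non-hyperbolic homoclinic class with one-dimensional center is the support of an
ergodic measure with a zero Lyapunov exponent;
\item if $\dim M=3$ and $f$ is not a limit of diffeomorphisms with a homoclinic tangency or a
heterodimensional cycle, then every homoclinic class of $f$ is hyperbolic.
\end{enumerate}
\end{corollary}

\begin{proof}
A generic class with two different indices is the support of a non-hyperbolic ergodic
measure~\cite[Section 1.1]{ccgwy}, which gives item 1. In item 2, every non-trivial class is
partially hyperbolic with $E^s\ne0$ and $E^u\neq0$ by~\cite{c1,cp}. So a non-hyperbolic class would
have one-dimensional center, hence two indices. Then $f$ would be a limit of diffeomorphisms with a
heterodimensional cycle~\cite[Section 2]{cp}.
\end{proof}

Thus in dimension three the C$^1$ Palis conjecture is reduced to excluding chain recurrence classes
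without periodic points.

\medskip
We use the following known facts. They hold for generic $f$, and for $f^{-1}$, with $i=\ind(p)$.
\begin{enumerate}
\item[(G1)] Periodic points are hyperbolic and homoclinic classes are chain recurrence
classes~\cite{bc1}. In a class, the indices form an interval, and periodic orbits of equal index are
homoclinically related~\cite{abcdw}.
\item[(G2)] If $f$ is a limit of diffeomorphisms $g$ with a heterodimensional cycle between
$\orb(p_g)$ and an orbit of index $i-1$, then $H(p)$ contains a periodic point of index $i-1$
\cite[Section 2.4]{ccgwy}.
\item[(G3)] Let $E\oplus F$ be a dominated splitting on $H(p)$. If $\dim E=i$ and $E$ is not
contracted, then $\chi_i$ takes values arbitrarily close to $0$ on the periodic orbits homoclinically
related to $p$. If $\dim E$ is less than every index in $H(p)$, then $E$ is contracted~\cite{w2}.
\item[(G4)] If $2\le i<\dim M$, if $\chi_i$ takes values arbitrarily close to $0$ on the periodic
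orbits homoclinically related to $p$, and if $H(p)$ has no dominated splitting of index $i-1$, then
the hypothesis of (G2) holds (\cite{bcdg}, see \cite[Proposition 3.1]{ccgwy}).
\end{enumerate}
They reduce the Main Theorem to the following statement.

\begin{theoa}
For C$^1$-generic $f\in\diff^1(M)$, let $H(p)$ be a homoclinic class with one-dimensional center
and $\ind(p)=\dim E^s+1$. Then $H(p)$ either is hyperbolic or contains a periodic point of index
$\dim E^s$.
\end{theoa}

Indeed, the last assertion of the Main Theorem is Theorem A for $f$ or $f^{-1}$. Now suppose that
items 1, 2 and 3 all fail. Then all indices in $H(p)$ equal $i$ by (G1), and there is a dominated
splitting $E\oplus F$ of index $i$. Up to replacing $f$ by $f^{-1}$, the exponent $\chi_{i+1}$ stays
away from $0$ on the orbits related to $p$. By (G3), $F$ is expanded. So $E$ is not contracted and
$\chi_i$ accumulates on $0$. By (G4) and (G2), $E$ has a dominated splitting $E^s\oplus E^c$ with
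$\dim E^c=1$ (where $E^s=0$ if $i=1$), and $E^s$ is contracted by (G3). This contradicts Theorem A.

\medskip
One case of Theorem A is known, see \cite[Section 1.2]{bc2} and \cite[Section 2]{cp}. We recall why.

\begin{Lemma}\label{known}
For C$^1$-generic $f$, a homoclinic class $H(p)$ with one-dimensional center such that
$W^{ss}(x)\cap H(p)=\{x\}$ for all $x\in H(p)$ is hyperbolic.
\end{Lemma}

\begin{proof}
By the Main Theorem of~\cite{bc2}, $H(p)$ lies in a locally invariant submanifold tangent to
$E^c\oplus E^u$. By the smoothing proposition of \cite[Section 1.1]{bc2}, $f$ is a limit of smooth
diffeomorphisms $g$ whose maximal invariant set in a fixed neighborhood of $H(p)$ lies in a smooth
locally invariant submanifold $S_g$. In particular $S_g$ contains the chain recurrence class of $p_g$.
We may take $g|_{S_g}$ Kupka--Smale. Pujals and Sambarino~\cite{ps} proved that, for a C$^2$ Kupka--Smale
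diffeomorphism, a chain transitive set with a dominated splitting into a contracted bundle and a
line bundle is hyperbolic unless it is a union of circles without periodic points (see also
\cite[Section 1.2]{bc2}). Applied to $g^{-1}|_{S_g}$, this shows that the chain recurrence class of $p_g$ is
hyperbolic.

For $n\ge1$ and $W$ in a countable basis of open sets of $M$, consider the diffeomorphisms having
a point of period $n$ in $W$ whose chain recurrence class is hyperbolic. They form an open set, and a
generic $f$ is on the boundary of none of these sets. We conclude by taking for $n$ the period of $p$,
and for $W$ a set that isolates $p$ among the points of period $n$.
\end{proof}

Let $O$ be a periodic orbit of index $\dim E^s+1$ in a class with one-dimensional center. We say that
$g$ near $f$ has a \emph{strong cycle with $O$} if it has a periodic orbit $Q\ne O_g$ near the class such that
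\[
W^u(O_g)\cap W^{ss}(Q)\neq\emptyset\qquad\text{and}\qquad W^{uu}(Q)\cap W^s(O_g)\ne\emptyset .
\]
The new ingredient is the following perturbation result.

\begin{theob}
Let $f$ satisfy {\rm(G1)}, and let $H$ be a homoclinic class with one-dimensional center whose periodic
points all have index $\dim E^s+1$. Assume that two distinct points of $H$ lie on the same strong
stable manifold. Then there is a periodic orbit $O\subset H$ such that every C$^1$-neighborhood of $f$
contains a diffeomorphism having a strong cycle with $O$.
\end{theob}

Theorem B is proved in Sections~\ref{s.periodic}--\ref{s.cycle}, and Theorem A is deduced in
Section~\ref{s.last}.

\section{The perturbation when one of the two points is periodic}\label{s.periodic}

Let $f$ and $H$ be as in Theorem B. We write $v=v^s+v^c+v^u$ along the splitting, and put
$v^{sc}=v^s+v^c$ and $E^{sc}=E^s\oplus E^c$. We use an adapted metric~\cite{g1}, in which contraction,
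expansion and domination hold after one iterate.

Fix a small neighborhood $V$ of $H$, narrow closed cone fields $\cC^s,\cC^u$ on $V$ around $E^s,E^u$, and
$\lambda\in(0,1)$, with the following property for all $g$ near $f$: the map $Dg^{-1}$ sends $\cC^s$ strictly
into itself and expands its vectors by more than $\lambda^{-1}$, and $Dg$ does the same for $\cC^u$.
Fix $\delta_0>0$ small. A pair $(y,z)$ of points of $H$ is \emph{aligned} if $0<d(y,z)\le\delta_0$ and
$\exp_y^{-1}(z)\in\cC^s(y)$. The following facts are standard consequences of domination.
\begin{enumerate}
\item[(C1)] If $(y,z)$ is aligned, then $d(f^{-1}y,f^{-1}z)\ge\lambda^{-1}d(y,z)$, and
$(f^{-1}y,f^{-1}z)$ is aligned unless this distance exceeds $\delta_0$.
\item[(C2)] If all forward iterates of $(y,z)$ are aligned, then $z\in W^{ss}(y)$.
\item[(C3)] For each $\theta>0$ there is $m\geq 0$ such that, if $y\ne z$ are close enough and
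$v=\exp_y^{-1}(z)$ satisfies $|v^s|\ge\theta|v|$, then $(f^{-m}y,f^{-m}z)$ is aligned.
\end{enumerate}

We only use neighborhoods $\cU$ of $f$ defined by a small uniform bound on the distance between
$1$-jets. Perturbations in $\cU$ with disjoint supports can then be performed together without leaving $\cU$.
We need the following form of Hayashi's connecting lemma~\cite{h2}.

\begin{Lemma}\label{connecting}
Given $\cU$, there are $N\ge1$, $\rho>1$ and $r_0>0$ with the following property. Let $B=B(x,r)$ and
$B'=B(x,r/\rho)$ be open balls with $r\le r_0$, such that the \emph{levels} $B,f(B),\dots,f^N(B)$ have
disjoint closures. Let $g\in\cU$ coincide with $f$ near these closures, and let $z$ be a point outside
the levels whose forward $g$-orbit meets $B'$. Then there are $g'\in\cU$, equal to $g$ outside
$B\cup\dots\cup f^{N-1}(B)$, and a segment of $g'$-orbit from $z$ to $f^N(x)$, such that
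\begin{enumerate}
\item each point of the segment lies in a level, or on the $g$-orbit of $z$ before its first visit to $B'$;
\item the endpoint $f^N(x)$ is the only point of the segment in $f^N(B')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $x_1,\dots,x_l$ be the successive visits of the $g$-orbit of $z$ to $B$, up to its first visit $x_l$ to $B'$.
The theorem on perturbation boxes \cite[Th\'eor\`eme 2.1]{bc1} gives $h\in\cU$, equal to $f$ outside
$B\cup\dots\cup f^{N-1}(B)$, and integers $1=n_0<\dots<n_s\le l$, such that
\[
h^N(x_{n_j})=f^N(x_{n_{j+1}-1})\quad(0\le j<s),\qquad h^N(x_{n_s})=f^N(x).
\]
Here $N$ is the order of the boxes. The constants $\rho,r_0$ come from a finite atlas of the charts given by
that theorem, and are chosen so that $B$ contains a tiled cube with $B'$ inside one tile. The theorem is applied to the pairs
$(x_j,x_j)$, $j<l$, that lie in the cube, and to $(x_l,x)$. Points of $B$ outside the cube satisfy $h^N=f^N$.

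Let $g'=h$ on the levels and $g'=g$ elsewhere. An orbit can enter the levels only through $B$. So the
$g'$-orbit of $z$ follows the $g$-orbit until $x_1$, climbs the levels to $f^N(x_{n_1-1})$, follows the
$g$-orbit from there to $x_{n_1}$, and so on until $f^N(x)$. Its earlier visits to $f^N(B)$ are the points
$f^N(x_{n_j-1})$, and $x_{n_j-1}\notin B'$.
\end{proof}

\begin{Lemma}\label{periodic}
Theorem B holds if some periodic point $q\in H$ has a point $y\ne q$ in $W^{ss}(q)\cap H$.
\end{Lemma}

\begin{proof}
Let $Q=\orb(q)$ and let $O\ne Q$ be another periodic orbit in $H$. By (G1) there is
$w\in W^{uu}(Q)\cap W^s(O)$. Given $\cU$, take a ball $B$ centered at $y$ so small that its levels have
disjoint closures, which avoid $\overline{\orb(w)}$, the points $f^m(y)$ with $m>N$, and a small local
unstable manifold of $O$. Since $y\in\overline{W^u(O)}$, some point $z$ of this local manifold has a forward
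iterate in $B'$. Lemma~\ref{connecting} puts $f^N(y)$ on the unstable manifold of $O$. It changes nothing near
the forward orbit of $f^N(y)$ or near $\overline{\orb(w)}$, so we get a strong cycle.
\end{proof}

In the rest of the proof of Theorem B we may therefore assume that
\begin{equation}\label{star}
W^{ss}(q)\cap H=\{q\}\quad\text{for every periodic point }q\in H.\tag{$*$}
\end{equation}
We fix a periodic orbit $O\subset H$ and put $X=W^s(O)\cap W^u(O)$. By (G1), $X$ is a dense subset of $H$.
At its points the two manifolds are tangent to $E^{sc}$ and $E^u$, hence transverse.

\section{Existence of large stable discs at the homoclinic points}

Although $E^c$ need not be contracted, \eqref{star} gives $X$ a local product structure. The two lemmas of
this section are close in spirit to the results on chain-hyperbolic classes in~\cite{c1,cp}. We give direct
proofs, since we make no assumption on $f$ outside the class.

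\begin{Lemma}\label{continuum}
For $\delta>0$ small enough, a compact connected set $\gamma\subset H$ with $\diam f^n(\gamma)\le\delta$ for all
$n\in\mathbb Z$ has at most one point.
\end{Lemma}

\begin{proof}
Suppose that $\gamma$ has more than one point. Fix a small $\theta>0$. If $\delta$ is small, then for $y\neq z$ in
$\gamma$ the vector $v=\exp_y^{-1}(z)$ satisfies $|v^s|<\theta|v|$: otherwise, by (C3) and (C1), the backward
orbits would separate by more than $\delta$. Symmetrically $|v^u|<\theta|v|$. So in a chart $\gamma$ projects
injectively to $E^c$. It is therefore an arc, and a graph over $E^c$ with small Lipschitz constant. The same is true of its iterates.

Let $x$ be an interior point of this arc, and let $\Sigma$ be the compact set $\bigcup_{w\in\gamma}W^{uu}_\delta(w)$.
We claim that $W^{ss}(z)$ meets $\Sigma$ for every $z\in H$ near $x$. In the exponential chart at $x$,
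parametrize $\gamma$ by $t\in E^c(x)$. Parametrize $W^{uu}_\delta(\gamma(t))$ as a graph by $u\in E^u(x)$, and
$W^{ss}_\delta(z)$ as a graph by $\sigma\in E^s(x)$, with the parameter $0$ at $\gamma(t)$ and at $z$. Let
$\Phi_z(\sigma,t,u)$ be the difference of the two points so obtained. It is continuous in all its variables, and
\[
|\Phi_x(\sigma,t,u)-(t+u-\sigma)|\le\tfrac12|t+u-\sigma|
\]
if $\theta,\delta$ are small. Hence $\Phi_x$ has non-zero degree on a small sphere around $0$. So does $\Phi_z$ for $z$
near $x$, and the claim follows.

A point of $W^{ss}(z)\cap\Sigma$ has both limit sets in the chain recurrence class $H$, so it belongs to $H$.
If $z$ is periodic, \eqref{star} shows that this point is $z$. Periodic points are dense in $H$, so $\Sigma$
contains a neighborhood of $x$ in $H$, and in particular a point of $X$. Hence $\gamma$ meets $W^u(O)$. For all large $n$
the arc $f^{-n}(\gamma)$ then lies within $2\delta$ of $O$, and so it is contained in the local unstable manifold of $O$.
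This is impossible, because its chords are nearly parallel to $E^c$.
\end{proof}

We fix such a $\delta$. We take it small enough for the set
$W^u_{r}(O)=\{y: d(f^{-n}y,O)\le r\text{ for all }n\ge0\}$ with $r=2\delta$ to be a compact part of an embedded local
unstable manifold, and likewise for $W^s_{2\delta}(O)$.

\begin{Lemma}\label{product}
For every $\theta>0$ there is $r>0$ such that, for each $z\in X$, the manifold $W^s(O)$ contains the image under
$\exp_z$ of the graph of a C$^1$ map $\varphi$ from the $r$-ball of $E^{sc}(z)$ to $E^u(z)$, with $\varphi(0)=0$
and $\|D\varphi\|\le\theta$.

Consequently, for $w,z\in X$ close enough there is a point $[w,z]\in X\cap W^{uu}_\delta(w)$ such that, uniformly,
\begin{equation}\label{bracket}
\exp_z^{-1}[w,z]=(\exp_z^{-1}w)^{sc}+o(d(w,z)).
\end{equation}
\end{Lemma}

\begin{proof}
We give $W^s(O)$ its manifold topology. Let $0<\delta'\le\delta$. We first show that there is $r'>0$ such that every
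path $\sigma$ in $W^s(O)$ which starts in $X$ and has diameter at most $r'$ in $M$ satisfies
$\diam f^n(\sigma)<\delta'$ for all $n\ge0$.

If not, take counterexamples $\sigma_k$ whose diameters tend to $0$. For each $k$ we have $\diam f^n(\sigma_k)\to0$ as $n\to+\infty$,
so $t\mapsto\sup_{n\ge0}\diam f^n(\sigma_k[0,t])$ is continuous. After shortening $\sigma_k$, we may assume that
$\sup_{n\geq0}\diam f^n(\sigma_k)=\delta'$. This supremum is attained at some time $n_k$, and $n_k\to\infty$. A Hausdorff limit
$\gamma$ of the sets $f^{n_k}(\sigma_k)$ is connected, has diameter $\delta'$, and all its iterates have diameter at most $\delta'$.
Each point of $\gamma$ is chain attainable from $H$, because $\sigma_k$ shrinks to a point of $H$. From each point of $\gamma$
the orbit $O$ is chain attainable, because $\gamma\subset\overline{W^s(O)}$. Thus $\gamma\subset H$, contrary to
Lemma~\ref{continuum}.

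Let $S$ be the path component of $z$ in $W^s(O)\cap B(z,r'/2)$. The forward orbit of any point of $S$ stays
$\delta'$-close to that of $z$. Hence $f^n(S)\subset W^s_{2\delta'}(O)$ for some $n$. This has two consequences.
First, $S$ is relatively compact in $W^s(O)$, so it is closed in $B(z,r'/2)$. Second, by domination, the tangent
spaces of $S$ are as close to $E^{sc}(z)$ as we wish if $\delta'$ is small. So in the chart $\exp_z$ the projection
from $S$ to $E^{sc}(z)$ is a local diffeomorphism along which radial segments can be lifted up to a length
comparable to $r'$. This gives the graph.

For $w$ close to $z$, the disc $W^{uu}_\delta(w)\subset W^u(O)$ crosses this graph, at a point of $X$ that we call $[w,z]$.
Formula~\eqref{bracket} holds because the slopes of both discs tend uniformly to $0$ at small scales.
\end{proof}

\section{Existence of a return which is separated from the past}

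We use the following notation. Given points $x_L\to\xi\in H$ and scales $D_L\to0$, the \emph{rescaled chart at $x_L$} is
\[
\Theta_L(w)=D_L^{-1}\big(\exp_\xi^{-1}(w)-\exp_\xi^{-1}(x_L)\big)\in T_\xi M .
\]
We write $w_L\tends v$ when $\Theta_L(w_L)\to v$. For fixed $t\in\mathbb Z$, the map $f^t$, read in the rescaled charts at
$x_L$ and $f^t(x_L)$, converges to $Df^t(\xi)$ in the C$^1$ topology on bounded sets. By \eqref{bracket}, for points of $X$,
\begin{equation}\label{slide}
w_L\tends v\ \text{ and }\ w'_L\tends v'\quad\Longrightarrow\quad [w_L,w'_L]\tends v^{sc}+(v')^u .
\end{equation}

The next lemma is the heart of the proof. As in Pugh's closing lemma~\cite{pu}, we start from a closest pair.
Here the pair is chosen among aligned pairs, under a bound on the total length of the two pasts.

\begin{Lemma}\label{selection}
There are points $a_L\in X$ converging to some $\xi\in H$, scales $D_L\to0$ and integers $n_L\to+\infty$ such that, in the
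rescaled charts at $a_L$:
\begin{enumerate}
\item[(a)] $d(f^t a_L,f^{t'}a_L)/D_L\to\infty$ for any integers $t\ne t'$;
\item[(b)] $f^{n_L}(a_L)\tends\beta$, where $\beta^u=0$ and $\beta^s\ne0$;
\item[(c)] there is an open set $G\subset E^{sc}(\xi)$, containing the segment from $\beta$ to $\beta^s$, such that no sequence
$\Theta_L(f^{-T_L}a_L)$ with $T_L\ge0$ has an accumulation point in $G+E^u(\xi)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $z\in X$, define the \emph{length of its past} by
\[
\ell(z)=\min\{n\ge0: f^{-n}(z)\in W^u_\delta(O)\}.
\]
Then $\ell(f^{j}z)\le\ell(z)+j$ and $\ell(f^{-j}z)=\max(\ell(z)-j,0)$ for $j\ge0$. Choose $\kappa\geq0$ with
$f^{-\kappa}(W^u_{2\delta}(O))\subset W^u_\delta(O)$. Since $[w,z]\in W^{uu}_\delta(w)$, we have
\begin{equation}\label{length}
\ell([w,z])\le\ell(w)+\kappa .
\end{equation}
For each $\ell_0$, the points with $\ell\le\ell_0$ lie in a compact part of an embedded submanifold, which is tangent to $E^u$ at its points in $H$. Hence:
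\begin{equation}\label{chord}
\text{short chords between points of $X$ with $\ell\le\ell_0$ are nearly parallel to $E^u$.}
\end{equation}

\emph{Step 1: a closest aligned pair.} Put
\[
D_L=\inf\{d(y,z):\ y,z\in X,\ (y,z)\text{ is aligned},\ \ell(y)+\ell(z)\le L\}.
\]
By \eqref{chord}, $D_L>0$. By assumption, $H$ contains two points on the same strong stable manifold. Their forward iterates
become arbitrarily close, with a chord in the interior of $\cC^s$, and can be approximated by points of $X$. Hence $D_L\to0$ as $L\to\infty$.

Choose a pair $(y_L,z_L)$ as in the definition of $D_L$, with $d(y_L,z_L)\le2D_L$. Passing to a subsequence of the integers $L$,
we get $y_L\to\xi$ and, in the rescaled charts at $y_L$, $z_L\tends\zeta$. The vector $\zeta$ is non-zero and lies in $\cC^s(\xi)$, so
$\zeta^s\ne0$. We use these charts until Step 5.

\smallskip
\emph{Step 2: there is no quick return.} We claim that $d(f^Ty_L,y_L)/D_L\to\infty$ for every $T\ge1$. Otherwise
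$f^T(\xi)=\xi$. Since $Df^T(\xi)-\mathrm{Id}$ is invertible, we get $d(y_L,\xi)=O(D_L)$ along a subsequence. As $\zeta^s\neq0$, after
a further extraction one of the sequences $y_L$, $z_L$, say $w_L$, is such that $D_L^{-1}\exp_\xi^{-1}(w_L)$ converges to a vector with
non-zero $E^s$ component.

By (C3), a fixed backward iterate of $(\xi,w_L)$ is aligned for large $L$. By (C1), we can go on iterating backward, through aligned
pairs, until the distance is at least $\delta_0/\|Df^{-1}\|$. The number of iterates needed tends to infinity. In the limit we get a pair
$(q,w)$, with $q\in\orb(\xi)$ and $w\in H\setminus\{q\}$, all of whose forward iterates are aligned. By (C2) this contradicts \eqref{star}.

The claim remains true if $y_L$ is replaced by any point at distance $O(D_L)$ from it.

\smallskip
\emph{Step 3: the point with the shortest past.} Fix $R>\max(|\zeta^s|,|\zeta^c|)$ and let
\[
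\Omega=\{v\in T_\xi M:\ |v^s|<R,\ |v^c|<R,\ |v^u|<1\}.
\]
Let $a_L$ minimize $\ell$ on $X\cap\Theta_L^{-1}(\Omega)$. For large $L$ this set contains $y_L$ and, by \eqref{slide}, $[z_L,y_L]$.
So \eqref{length} gives
\begin{equation}\label{half}
2\ell(a_L)\le L+\kappa .
\end{equation}
Passing to a subsequence, $a_L\tends\alpha\in\overline\Omega$. Since $\zeta^s\ne0$, the limit of one of the sequences $y_L,z_L$, say $w_L$, has
an $E^s$ component different from $\alpha^s$. Put $b_L=[w_L,a_L]$. Then $b_L\tends\omega$, where
\[
\omega^u=\alpha^u,\qquad \omega^s\ne\alpha^s,\qquad|\omega^s|<R,\qquad|\omega^c|<R .
\]
Define two open subsets of $E^{sc}(\xi)\setminus\{\alpha^{sc}\}$:
\begin{itemize}
\item $G_1$ is the set of $v\ne\alpha^{sc}$ with $|v^s|<R$ and $|v^c|<R$;
\item $G_2$ is the set of $v\ne\alpha^{sc}$ such that, for some $j\ge0$, the vector $Df^j(\xi)(v-\alpha^{sc})$ has norm less than $1$ and lies in
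the interior of $\cC^s$.
\end{itemize}
The point $\omega^s+\alpha^c$ is in $G_2$, because it differs from $\alpha^{sc}$ by a non-zero vector of $E^s$. All the other points of the segment
from $\omega^{sc}$ to $\omega^s+\alpha^c$ are in $G_1$.

\smallskip
\emph{Step 4: the past of $a_L$ avoids $G_1\cup G_2$.} Suppose that, along a subsequence, $c_L=f^{-T_L}(a_L)\tends v$ with $T_L\ge0$ and
$v^{sc}\in G_1\cup G_2$. Since $v^{sc}\ne\alpha^{sc}$, Step 2 gives $T_L\to\infty$, and \eqref{chord} gives $\ell(a_L)\to\infty$. Therefore
\begin{equation}\label{gain}
\ell(a_L)-\ell(c_L)=\min(T_L,\ell(a_L))\longrightarrow\infty .
\end{equation}
If $v^{sc}\in G_1$, then $[c_L,y_L]\tends v^{sc}\in\Omega$. By \eqref{length} and \eqref{gain}, $\ell([c_L,y_L])<\ell(a_L)$ for large $L$.
This contradicts the choice of $a_L$.

If $v^{sc}\in G_2$, take the corresponding $j$ and put $c'_L=[c_L,a_L]$, so that $c_L'\tends v^{sc}+\alpha^u$. For large $L$ the pair
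$(f^ja_L,f^jc'_L)$ is aligned and its distance is less than $D_L$. By \eqref{length}, \eqref{half} and \eqref{gain},
\[
\ell(f^ja_L)+\ell(f^jc'_L)\le L+2\kappa+2j-\big(\ell(a_L)-\ell(c_L)\big)\le L
\]
for large $L$. This contradicts the definition of $D_L$.

\smallskip
\emph{Step 5: joining $a_L$ to $b_L$.} Both are transverse intersections of $W^u(O)$ and $W^s(O)$. By the inclination lemma, every
neighborhood of $a_L$ in $W^{uu}(a_L)$ contains points of $X$ that come arbitrarily close to $b_L$ at arbitrarily large times. Replace $a_L$ by such a
point, at distance $o(D_L)$ from it along $W^{uu}(a_L)$, so that $f^{n_L}(a_L)\tends\omega$ with $n_L\to\infty$. All backward iterates move by $o(D_L)$, uniformly,
so the conclusions of Steps 2 and 4 persist.

Centering the charts at $a_L$ translates all limits by $-\alpha$. The lemma holds with $\beta=\omega-\alpha$ and $G=(G_1\cup G_2)-\alpha^{sc}$.
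\end{proof}

\section{The perturbations to get a strong cycle}\label{s.cycle}

We keep the data of Lemma~\ref{selection}, with the charts $\Theta_L$ centered at $a_L$. Let $\cU$ be a neighborhood of $f$.

We first prepare the connection towards $O$. Take a point of $X$ whose distance to $\xi$ is much smaller than the radius of the stable discs of
Lemma~\ref{product}. Its stable disc is crossed transversally by every disc of radius $\delta$ and dimension $\dim E^u$ which is tangent to $\cC^u$ and centered near $\xi$.
Compact parts of $W^s(O_g)$ vary continuously with $g$. So, after shrinking $\cU$, there is a neighborhood $V_\xi$ of $\xi$ such that
\begin{equation}\label{exit}
W^{uu}(q,g)\cap W^s(O_g)\ne\emptyset\quad\text{for all $g\in\cU$ and all $q\in V_\xi$ whose $g$-orbit lies in $V$.}
\end{equation}

Next we push the return $f^{n_L}(a_L)$ from $\beta$ to $\beta^s$. Lemma~\ref{connecting} only allows a displacement much smaller than its support,
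so we apply it several times, during consecutive time intervals. The supports grow along $E^u$ when they are brought to time $0$. This is harmless,
because (c) puts no bound on the $E^u$ component.

\begin{Lemma}\label{push}
There is $c>0$ such that, for large $L$, there are $g\in\cU$ and a segment of $g$-orbit $z_0=a_L,\dots,z_n=\Theta_L^{-1}(\beta^s)$, lying within
$O(D_L)$ of $H$, with the following properties. Put $B_*=\Theta_L^{-1}(B(\beta^s,c))$.
\begin{enumerate}
\item $z_n$ is the only point of the segment in $B_*$, and $g=f$ on $f^{-1}(B_*)$.
\item The set $O\cup\{f^{-T}(a_L):T\ge0\}$ is disjoint from $B_*$, and $g=f$ on it.
\item For any fixed $T$ and $C$, and $L$ large, $g=f$ on the balls $B(f^ja_L,CD_L)$, $0\le j\le T$, and $n>T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $N,\rho$ be given by Lemma~\ref{connecting}, and let $C_0$ bound the norms of the projections $v\mapsto v^s$ and $v\mapsto v^c$ over $H$. Choose $\eta>0$ so that
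$G$ contains the closed $2C_0\eta$-neighborhood in $E^{sc}(\xi)$ of the segment $[\beta,\beta^s]$. Then choose $k\ge1$ with $|\beta^c|/k<\eta/\rho$. For $1\le m\le k$ put
\[
v_m=\beta^s+\Big(1-\frac mk\Big)\beta^c,\qquad o_m=\Theta_L^{-1}(v_m),\qquad t_m=-(k-m+1)(N+1),
\]
and put $o_0=f^{n_L}(a_L)$. Let $B_m$ be the ball with center $f^{t_m}(o_m)$ and radius $\eta D_L\|Df^{t_m}|_{E^c(\xi)}\|$, and let $B_m'$ be the
concentric ball whose radius is $\rho$ times smaller. By the choice of $k$, for large $L$,
\begin{equation}\label{relay}
f^{t_m}(o_{m-1})\in B'_m\qquad(1\le m\le k).
\end{equation}

The level $f^j(B_m)$, $0\le j\le N$, lies within $O(D_L)$ of $f^{t}(a_L)$ for $t=t_m+j$. We call $t$ its time. These times are distinct and negative, so by (a) all levels have
disjoint closures for large $L$.

The set $\Theta_L(f^{-t_m}B_m)$ converges to an ellipsoid centered at $v_m$. Its vectors $v$ satisfy $|(v-v_m)^c|\le C_0\eta$ by the choice of the radius, and
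$|(v-v_m)^s|\le C_0\eta$ by domination. So this ellipsoid is a compact subset of $G+E^u(\xi)$. Likewise $\Theta_L(f^{N+1}B'_k)$ converges to an ellipsoid centered at $\beta^s$.
We choose $c$ so that $B_*\subset f^{N+1}(B_k')$ for large $L$, and we give $B_*$ the time $0$.

Suppose that for infinitely many $L$ a point $f^{-T_L}(a_L)$, $T_L\ge0$, lies in the set with time $t$, which is a level or $B_*$. Then $\Theta_L(f^{-T_L-t}a_L)$ is bounded and
accumulates only in $G+E^u(\xi)$. By (c), we have $0<-T_L-t\le k(N+1)$ for large $L$, and this contradicts (a). So the backward orbit of $a_L$ avoids $B_*$ and all levels.
These sets are open, so $O$ avoids them too.

Now apply Lemma~\ref{connecting} to $z=a_L$ and to $B_1,\dots,B_k$ in turn. The first application is possible by \eqref{relay}, since $n_L+t_1>0$. After the $m$-th one, with $m<k$,
the orbit of $a_L$ reaches $f^{t_m+N}(o_m)$. Its next point is $f^{t_{m+1}}(o_m)$, which lies in $B'_{m+1}$ by \eqref{relay}, so we can continue.

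After $k$ steps we have $g\in\cU$ and a segment from $a_L$ to $f^{-1}(o_k)$. It is contained in the union of $H$ and the levels, and it meets $f^N(B'_k)$ only at its endpoint.
Adding $o_k$ to it gives item 1. Items 2 and 3 follow from the previous paragraph and from (a), since $g=f$ outside the levels.
\end{proof}

It remains to close this segment in such a way that $a_L$ lies exactly on the strong stable manifold of the new periodic orbit.

\begin{Lemma}\label{close}
For large $L$ there is $g'\in\cU$, with $O_{g'}=O$, having a periodic point $q\in B_*$ whose orbit lies in $V$ and such that $a_L\in W^u(O,g')\cap W^{ss}(q,g')$.
\end{Lemma}

\begin{proof}
We may assume that $C_0c<1$. Let $\Delta_n$ be the disc of a small fixed radius centered at $z_n$ which is parallel to $E^s(\xi)$ in the chart $\exp_\xi$. It is tangent to $\cC^s$, and
$\Theta_L(\Delta_n)\subset E^s(\xi)$. Since $g^{-1}$ preserves and expands $\cC^s$, pulling back gives discs $\Delta_j$ of the same inner radius, centered at $z_j$ and tangent to $\cC^s$,
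such that $g$ maps $\Delta_j$ into $\Delta_{j+1}$ and contracts it by $\lambda$. Let $\Delta\subset\Delta_0$ be the closed disc of radius $(|\beta^s|+1)D_L$ around $a_L$.

For any fixed $T$ and large $L$, item 3 of Lemma~\ref{push} shows that $\Delta$ is tangent to $Df^{-T}(\cC^s)$. Hence its tangent spaces converge to $E^s(\xi)$ as $L\to\infty$.
So $\Theta_L(\Delta)$ is the graph of a map $\psi_L$ from a domain of $E^s(\xi)$ to $E^c(\xi)\oplus E^u(\xi)$, with $\psi_L(0)=0$ and $\|\psi_L\|_{C^1}\to0$.

Fix a bump function $\phi$ on $T_\xi M$, supported in $B(\beta^s,c/2)$ and equal to $1$ on $B(\beta^s,c/4)$. Define $h$ by
\[
\Theta_L\circ h\circ\Theta_L^{-1}(v)=v+\phi(v)\,\psi_L(v^s)
\]
on $B_*$, and by the identity elsewhere. Then $h$ tends to the identity in the C$^1$ topology, and it sends $\Delta_n\cap\Theta_L^{-1}(B(\beta^s,c/4))$ into $\Delta$.
Put $g'=h\circ g$. It differs from $g$ only on $f^{-1}(B_*)$, where $g=f$, so $g'\in\cU$ for large $L$. By item 2 of Lemma~\ref{push}, $O$ and the backward orbit of $a_L$ are
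unchanged. Hence $a_L\in W^u(O,g')$.

Fix $T$ with $2\lambda^T(|\beta^s|+1)<c/8$. For $0<j<n$, the disc $g^j(\Delta)$ avoids the support of $h$. For $j\le T$ this follows from (a) and item 3 of Lemma~\ref{push}.
For $j>T$ it holds because the disc has diameter less than $cD_L/8$ and contains $z_j\notin B_*$. The same bound on the diameter shows that $g^n(\Delta)$ lies in
$\Delta_n\cap\Theta_L^{-1}(B(\beta^s,c/4))$. Therefore
\[
(g')^n(\Delta)=h(g^n(\Delta))\subset\Delta\cap B_* ,
\]
and $(g')^n$ contracts $\Delta$. Let $q$ be its fixed point. The orbit of $q$ lies within $O(D_L)$ of $H$. All forward iterates of $\Delta$ under $g'$ are small discs tangent to $\cC^s$,
so $\Delta\subset W^{ss}(q,g')$. In particular $a_L\in W^{ss}(q,g')$.
\end{proof}

Since $q\in B_*$, we have $q\notin O$, and $q\in V_\xi$ for large $L$. By Lemma~\ref{close} and \eqref{exit}, $g'$ has a strong cycle with $O$. This proves Theorem B.

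\section{Last perturbation to change the index}\label{s.last}

We finally move the strong cycle to one of Wang's weak orbits. This step follows \cite[Section 2.5]{cp} and \cite[Section 1.2]{bc2}.

\begin{Lemma}\label{last}
Let $f$ be generic and let $H$ be a non-hyperbolic homoclinic class with one-dimensional center. Let $O\subset H$ be a periodic orbit of index $i=\dim E^s+1$.
If $f$ is a limit of diffeomorphisms having a strong cycle with $O$, then it is a limit of diffeomorphisms $g$ having a heterodimensional cycle between $O_g$ and an orbit of index $i-1$.
\end{Lemma}

\begin{proof}
Fix a small $\e>0$. By (G3) there is a periodic orbit $P\ne O$, homoclinically related to $O$, with $\chi_i(P)\in(-\e,0)$. Take $g$ with a strong cycle, so close to $f$ that $P_g$ has the same
properties and that the chain recurrence class of $O_g$ is still partially hyperbolic. Let $Q$ be the periodic orbit of the cycle, and take $a\in W^u(O_g)\cap W^{ss}(Q)$ and
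$w\in W^{uu}(Q)\cap W^s(O_g)$.

We first arrange that $\chi_i(Q)>-\e$. If this fails, then $Q$ has index $i$. The intersections at $a$ and $w$ lie in the chain recurrence class of $O_g$, so by domination they are transverse
intersections of the stable and unstable manifolds. Thus $Q$ is homoclinically related to $O_g$, and hence to $P_g$.

Let $\Lambda$ be the hyperbolic set made of $Q$, $P_g$ and one transverse heteroclinic orbit in each direction. By shadowing, there are periodic orbits $Q_n$ that converge to $\Lambda$
in the Hausdorff topology and spend a proportion of time tending to $1$ near $P_g$. Then $\chi_i(Q_n)\to\chi_i(P_g)$. By continuity of the strong manifolds, there are points
$a_n\in W^{ss}(Q_n)$ and $w_n\in W^{uu}(Q_n)\cap W^s(O_g)$ with $a_n\to a$ and $w_n\to w$. For large $n$, the sets $Q_n$, $\orb(w_n)$ and $\{g^j(a_n):j\ge1\}$ lie in an arbitrarily
small neighborhood of the compact set
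\[
K=\Lambda\cup O_g\cup\orb(w)\cup(\orb(a)\setminus\{a\}),
\]
which does not contain $a$. Take diffeomorphisms $h_n$ tending to the identity, supported in a fixed small ball around $a$ away from $K$, with $h_n(a)=a_n$. For large $n$, the diffeomorphism
$h_n\circ g$ has a strong cycle with $O$ whose periodic orbit is $Q_n$, and $\chi_i(Q_n)>-\e$.

So we assume that $\chi_i(Q)>-\e$. Multiply $Dg$ along $E^c$ by $e^t$, $0\le t\le\e$, at each point of $Q$. Along this path of cocycles, $E^s$ and $E^u$ remain a strong stable and a strong unstable direction.
In this situation Gourmelon's version of Franks' lemma~\cite{g2} realizes the final cocycle by a perturbation of size $O(\e)$. It is supported in an arbitrarily small neighborhood of $Q$, and it
preserves $Q$ and, outside that neighborhood, the local manifolds $W^{ss}(Q)$ and $W^{uu}(Q)$. Both connections therefore survive, and $Q$ now has index $i-1$.
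\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $H(p)$ is not hyperbolic and has no periodic point of index $\dim E^s$. Then all its periodic points have index $\dim E^s+1$. By Lemma~\ref{known}, two of its points lie on the same
strong stable manifold. Theorem B and Lemma~\ref{last} give the hypothesis of (G2) for some periodic orbit $O\subset H(p)$. So $H(p)$ contains a periodic point of index $\dim E^s$, a contradiction.
\end{proof}

\end{document}
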